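\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\renewcommand{\qedsymbol}{Q.E.D.}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\U}{\mathcal U}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tA}{\widetilde A}
\newcommand{\ta}{\widetilde\alpha}
\newcommand{\w}{\mathrm w}
\newcommand{\QH}{\mathcal{QH}_{\mathrm{reg}}}
\newcommand{\rs}{\rightsquigarrow}
\newcommand{\act}{\curvearrowright}
\begin{document}

\title[Strong rigidity without the Haagerup property]{Strong rigidity of II$_1$ factors arising from Gaussian actions of groups without the Haagerup property}
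\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any countable group without the Haagerup property, and let $G\act X$ be a Bernoulli action or, more generally, a free quotient of a mixing Gaussian action. We prove that $L^\infty(X)$ is, up to unitary conjugacy, the only group measure space Cartan subalgebra of $L^\infty(X)\rtimes G$, and that the same holds in all amplifications. No rigid subgroup, normality or ICC assumption is needed. For Bernoulli actions the conclusion also holds for every non-amenable group that is weakly amenable, inner amenable, or a lattice in a product of two non-compact groups. We deduce a W$^*$-superrigidity theorem which contains the theorems of Popa and Ioana on Bernoulli actions of w-rigid groups, and which applies to inner amenable groups and to lattices in products.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies isomorphisms
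$$\theta:L^\infty(Y)\rtimes\Lambda\simeq (L^\infty(X)\rtimes_\sigma G)^t,\qquad t>0,$$
where $\Lambda\act Y$ is an arbitrary free ergodic probability measure preserving (p.m.p.) action of a countable group and $\sigma$ is a Bernoulli action, or one of its relatives. Popa's strong rigidity theorem ([Po3], Theorem 0.1) treats the case where $G$ is ICC, $t\le 1$, and $\Lambda$ has a suitably normal infinite subgroup with the relative property (T). It shows that $\theta$ then comes from a conjugacy of the actions. The step from von Neumann algebras to ergodic theory is the proof that $\theta$ matches the two Cartan subalgebras. We show that for this step it is enough that one of the two groups fails the Haagerup property.

Our assumptions on the countably infinite group $G$ and on its action $\sigma$ are the following.

\medskip\noindent
$(*)$ $\sigma$ is free, and is a quotient of the Gaussian action of a mixing orthogonal representation $\pi$ of $G$. We call $\sigma$ {\it tempered} if $\pi$ can be taken tempered, i.e.\ weakly contained in the regular representation. Bernoulli actions with any non-trivial standard base, and all their free quotients, satisfy $(*)$ and are tempered.

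\medskip\noindent
$(**)$ Either $(a)$ $G$ does not have the Haagerup property, i.e.\ it has no proper conditionally negative definite function; or $(b)$ $\sigma$ is tempered and $G\notin\QH$.

\medskip
Here $\QH$ is the class of Chifan and Sinclair ([ChS]). It consists of the groups with a tempered representation $(\kappa,\mathcal K)$ and a proper map $q:G\to\mathcal K$ such that $\sup_g\|q(hgh')-\kappa(h)q(g)\|<\infty$ for all $h,h'\in G$. The exact groups in $\QH$ are precisely the bi-exact groups ([PV3], Proposition 2.7). Note that the conditions on the group in $(a)$ and $(b)$ hold for $G$ as soon as they hold for some subgroup of $G$.

\begin{theorem}[Uniqueness of the Cartan decomposition]\label{main}
Assume $(*)$ and $(**)$, and let $t>0$. Let $\Lambda\act Y$ be any free ergodic p.m.p.\ action and let $\theta:L^\infty(Y)\rtimes\Lambda\simeq(L^\infty(X)\rtimes_\sigma G)^t$ be an isomorphism. Then $\theta(L^\infty(Y))$ is unitarily conjugate to $L^\infty(X)^t$. In particular, the two actions are stably orbit equivalent, and $L^\infty(X)\rtimes_\sigma G$ has the same fundamental group as the orbit equivalence relation of $\sigma$.
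\end{theorem}

The closest earlier results are due to Ioana ([Io]), for Bernoulli actions of ICC groups having an infinite normal subgroup with the relative property (T); to Ioana, Popa and Vaes ([IPV]), who added non-amenable ICC products of infinite groups; and to Boutonnet ([Bo]), who extended both to mixing Gaussian actions and to $2$-mixing s-malleable actions (with a spectral assumption in the product case). In these theorems $G$ is ICC, and the rigidity is carried by an infinite subgroup which is normal or nearly so. A second line of results holds for all actions of a given group, but needs some form of negative curvature, such as a splitting, an unbounded cocycle or bi-exactness ([PV1], [ChP], [Va], [PV2], [PV3]). Theorem \ref{main} uses neither kind of structure. It applies, for instance, to every group containing a copy of $\mathbb Z^2\rtimes SL(2,\mathbb Z)$, and to every group that does not embed coarsely into a Hilbert space.

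Popa has conjectured that the factor of a Bernoulli action of any non-amenable group has a unique Cartan subalgebra ([Po6]). For Cartan subalgebras of group measure space type we obtain:

\begin{corollary}\label{bern}
Let $G$ be non-amenable and let $\sigma$ be a Bernoulli action of $G$, or a free quotient of one. The conclusion of \ref{main} on $\theta$ holds in each of the following cases:

$(i)$ $G$ or $\Lambda$ does not have the Haagerup property.

$(ii)$ $G$ is weakly amenable, or $G$ is exact and not bi-exact.

$(iii)$ $G$ is inner amenable, or has an infinite subgroup with non-amenable centralizer.

$(iv)$ $G$ is a lattice in a product of two non-compact, locally compact second countable groups.
\end{corollary}

In $(ii)$, the case of groups that are both weakly amenable and bi-exact is the theorem of Popa and Vaes ([PV3]), which we quote; our contribution is the complementary case. An earlier result on Bernoulli actions of weakly amenable groups, with further assumptions on $G$ and on $\Lambda\act Y$, is due to Ding ([Di]).

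To pass from orbit equivalence to conjugacy we use known cocycle superrigidity theorems. Let $\mathcal B$ be the class of Bernoulli $\mathcal U_{\rm fin}$-superrigid groups of Bowen and Tucker-Drob ([BT]); the facts we need about it are listed in \ref{facts}. An infinite subgroup of a group is {\it wq-normal} if every proper subgroup $G_1$ containing it has infinite intersection with $gG_1g^{-1}$ for some $g\notin G_1$. A conjugacy $f:Y\simeq X$ of the actions, relative to $\delta:\Lambda\simeq G$, induces an isomorphism $\theta^{\delta,f}$ of the factors. A character $\gamma$ of $G$ induces the automorphism $\theta^\gamma(au_g)=\gamma(g)au_g$.

\begin{theorem}[W$^*$-superrigidity]\label{super}
Let $\sigma$ be a Bernoulli action of a non-amenable group $G$ with no non-trivial finite normal subgroup, and let $\Lambda\act Y$ be free, ergodic and p.m.p. Assume that one of \ref{bern}$(i)$--$(iv)$ holds and that $G$ or $\Lambda$ lies in $\mathcal B$. Both assumptions are satisfied when:

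$(1)$ $G$ or $\Lambda$ has an infinite wq-normal subgroup with the relative property {\rm (T)}; or

$(2)$ $G$ is inner amenable; or

$(3)$ $G$ is a lattice in a product of two non-compact, locally compact second countable groups.

\noindent If $\theta:L^\infty(Y)\rtimes\Lambda\simeq(L^\infty(X)\rtimes_\sigma G)^t$ with $0<t\le1$, then $t=1$ and $\theta=\Ad(u)\circ\theta^\gamma\circ\theta^{\delta,f}$ for a unitary $u$, a character $\gamma$ and a conjugacy $(\delta,f)$.
\end{theorem}

Case $(1)$ for $\Lambda$ contains Theorem 0.1 of [Po3] as stated there for Bernoulli actions. Case $(1)$ for $G$ contains Theorem A of [Io].

The proofs in [Po3], [Io], [IPV] and [Bo] begin by conjugating a rigid subalgebra into a group algebra. Under $(**)$ we have no such subalgebra, only an infinite {\it set} on which the relevant deformation converges uniformly. Our main technical result works with such sets. Let $\alpha_t$ be the malleable deformation of the Gaussian crossed product. Call a set {\it rigid} if $\alpha_t\to\id$ uniformly on it, and {\it tight} if the Fourier series $\sum_g a_gu_g$ of its elements converge uniformly, both in the norm $\|\cdot\|_2$.

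\begin{theorem}[Cartan conjugacy criterion]\label{crit}
Assume $(*)$, with $G$ arbitrary, and let $B$ be any Cartan subalgebra of $L^\infty(X)\rtimes_\sigma G$. Suppose that the set of elements $z$ with $zBz^*\subset B$ and $z^*Bz\subset B$ has a bounded rigid subset which is not tight. Then $B$ is unitarily conjugate to $L^\infty(X)$.
\end{theorem}

For normalizing unitaries that lie in $L(G)$, hence are fixed by $\alpha_t$, criteria of this kind are Theorem 4.2 of [Po3], Theorem 6.1 of [Io] and Theorem 3.1 of [Bo].

Here is an outline of the proofs. Section 1 collects consequences of mixing, in the spirit of [Po2], [Io] and [Bo]. Section 2 proves a reflection principle, which takes the place of the clustering analysis of [Po3]. It is obtained by applying Popa's symmetry $\beta$ to only finitely many Gaussian variables. Theorem \ref{crit} is proved in Section 3. In Section 4 we consider a second group measure space decomposition and its comultiplication $\Delta$, and show that rigid subsets of the range of $\Delta$ are tight in both tensor variables. In Section 5 we compare Gaussian and circular moments to show that infinitely many $\Delta(u_g)$ can never form a tight set. The deformation is therefore proper on $G$, and in Section 6 this contradicts $(**)$.

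Several ideas are borrowed. The comultiplication and the transfer of rigidity through it come from [PV1] and [Io]. The use of the failure of the Haagerup property to produce a rigid sequence is due to Peterson ([Pe]). Rigid sequences of normalizing unitaries are played against an abelian algebra in [PV1], [ChP] and [Va], for deformations that come from the group and fix $L^\infty(X)$. As far as we know, the reflection principle, its use in Section 3 and the argument of Section 5 are new.

Popa's conjecture itself is not settled here. Theorem \ref{main} concerns only Cartan subalgebras of group measure space type. Even for those, our results leave out the non-amenable groups that have the Haagerup property, lie in $\QH$ and are not weakly amenable, such as $\mathbb Z\wr\mathbb F_2$.

\section{Mixing properties of the Gaussian deformation}

\begin{notation}\label{nota}
The following notations are fixed throughout. Let $\pi:G\to\mathcal O(H)$ be a mixing representation on a separable real Hilbert space. Let $\tA$ be the Gaussian algebra of $H\oplus H$. It is generated by the unitaries $\w(\eta)=\exp(iW_\eta)$, where $W_\eta$ is a centered Gaussian variable of variance $\|\eta\|^2$, linear in $\eta\in H\oplus H$. Thus $\tA=A\ot A$, and we identify $A$ with the algebra $A\otimes1$ of $H\oplus0$. The representation $\pi\oplus\pi$ gives a mixing action $\sigma$ of $G$ on $\tA$. Put
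$$M=A\rtimes G\subset\tM=\tA\rtimes G.$$
We fix a $G$-invariant von Neumann subalgebra $A_0\subset A$ on which the action is free. Then $A_0$ is diffuse, and it is a Cartan subalgebra of the II$_1$ factor $M_0=A_0\rtimes G\subset M$.

The rotation of $H\oplus H$ by the angle $t$ and the reflection $1\oplus(-1)$ define automorphisms $\alpha_t$ and $\beta$ of $\tM$ fixing all $u_g$. They satisfy $\beta|_M=\id$ and $\beta\alpha_t=\alpha_{-t}\beta$ ([Po2], [Fu]). The map $\Phi_t=E_M\circ\alpha_t|_M$ multiplies the $n$-th Wiener chaos of each Fourier coefficient by $\cos^nt$. Hence, for $|t|\le\pi/2$, we have $0\le\Phi_t\le1$ on $L^2(M)$, and
$$\|\alpha_t(x)-x\|_2^2=2\langle(1-\Phi_t)x,x\rangle$$
increases with $|t|$. Nelson's hypercontractivity theorem ([Ne]) says that for $a\in A$ and $r=\cos t\in(0,1)$,
\begin{equation}
\|\Phi_t(a)\|_2\le\|a\|_{1+r^2},\qquad \|\Phi_t(a)\|_{1+r^{-2}}\le\|a\|_2.\tag{1.1.1}
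\end{equation}

The letter $F$ always denotes a finite subset of $G$, and $P_F(\sum_ga_gu_g)=\sum_{g\in F}a_gu_g$. This is an orthogonal projection on $L^2(\tM)$. It commutes with $\alpha_t$ and $E_M$, and $\|P_F(x)\|\le|F|\,\|x\|$.
\end{notation}

\begin{definition}
A set $S\subset M$ is {\it rigid} if $\lim_{t\to0}\sup_{x\in S}\|\alpha_t(x)-x\|_2=0$. It is {\it tight} if $\inf_F\sup_{x\in S}\|x-P_F(x)\|_2=0$. A sequence $(x_n)$ {\it escapes} if $\|P_F(x_n)\|_2\to0$ for all $F$. ``Bounded'' refers to the operator norm. A Cartan subalgebra $B\subset M_0$ is {\it exotic} if it is not unitarily conjugate to $A_0$.

A countable family $x=(x_i)$ in $M$ is {\it subunital} if $\sum x_i^*x_i\le1$ and $\sum x_ix_i^*\le1$. We apply maps to families term by term and write $\|x\|_2^2=\sum_i\|x_i\|_2^2$. For a subunital $x$ and $\zeta\in\tM$ we have $\|\zeta x\|_2\le\|\zeta\|_2$ and $\|x\zeta\|_2\le\|\zeta\|_2$.
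\end{definition}

We use Popa's intertwining theorem in the following form ([Po2], 2.1 and 2.3; [Po1], A.1).

\begin{theorem}\label{inter}
Let $(P,\tau)$ be a tracial von Neumann algebra with separable predual, $D\subset P$ a von Neumann subalgebra, $q\in P$ a non-zero projection and $Q\subset qPq$ an abelian von Neumann subalgebra. Assume there is no sequence $d_n\in\U(Q)$ with $\|E_D(xd_ny)\|_2\to0$ for all $x,y\in P$. Then there exist a non-zero partial isometry $w\in Pq$ and a $*$-homomorphism $\rho:Q\to D$ with $wx=\rho(x)w$ for all $x\in Q$. If moreover $P$ is a {\rm II}$_1$ factor and $Q,D$ are Cartan subalgebras of $P$, then they are unitarily conjugate.
\end{theorem}

In particular, an exotic Cartan subalgebra contains an escaping sequence of unitaries.

\begin{lemma}\label{mix}
Let $\xi\in\tM$ satisfy $\|\xi\|\le1$ and $\|E_M(\xi)\|_2<\delta$.

$1^\circ$. If $x_n\in(M)_1$ escapes, then $\limsup_n\|E_M(\xi^*x_n\xi)\|_2\le3\delta$.

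$2^\circ$. If $\xi$ is unitary, there is $F$ such that $\|x-P_F(x)\|_2\le\|[\xi,x]\|_2+4\delta$ for every subunital family $x$ in $M$.
\end{lemma}

\begin{proof}
By Kaplansky's theorem, approximate $\xi$ by a contraction $\xi_1$ in the span of the elements $(a\otimes c)u_g$, so closely that $\xi_0=\xi_1-E_M(\xi_1)$ satisfies $\|\xi-\xi_0\|_2<\delta$. We have $\|\xi_0\|\le2$. Put $T(x)=E_M(\xi_0^*x\xi_0)$. Since $\xi^*x\xi-\xi_0^*x\xi_0=(\xi-\xi_0)^*x\xi+\xi_0^*x(\xi-\xi_0)$, every subunital $x$ satisfies
$$\|E_M(\xi^*x\xi)-T(x)\|_2\le3\delta.$$
The element $\xi_0$ is a finite sum of terms $(1\otimes c)au_g$ with $a,c\in A$ and $\tau(c)=0$. For $x=\sum x_gu_g\in M$,
$$E_M\big((1\otimes c^*)x(1\otimes c')\big)=\sum_g\tau(c^*\sigma_g(c'))\,x_gu_g,$$
and $\tau(c^*\sigma_g(c'))\to0$ as $g\to\infty$ when $\tau(c)=0$. Hence $\|T-P_FTP_F\|\to0$ in the operator norm on $L^2(M)$, as $F\nearrow G$. This gives $1^\circ$.

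For $2^\circ$, choose $F$ with $\|(1-P_F)T\|\le\delta$, and note that $\|x-T(x)\|_2\le\|x-\xi^*x\xi\|_2+3\delta$.
\end{proof}

\begin{lemma}\label{nonrigid}
If $B\subset M_0$ is exotic and $0<|t|<\pi/2$, then $\inf_{d\in\U(B)}\|E_M(\alpha_t(d))\|_2=0$.
\end{lemma}

\begin{proof}
We first check that $B'\cap\tM\subset M$. Let $d_n\in\U(B)$ escape, and let $\xi\in B'\cap\tM$ be a contraction with $E_M(\xi)=0$. By \ref{mix}.$1^\circ$,
$$\|\xi\|_2^2=\tau(d_n^*\xi^*d_n\xi)\le\|E_M(\xi^*d_n\xi)\|_2\to0.$$
So $\xi=0$, as required.

Suppose now that $\|\Phi_t(d)\|_2\ge c>0$ for all $d\in\U(B)$. Then $\tau(d^*\alpha_t(d))=\langle\Phi_t(d),d\rangle\ge c^2$. Let $a\in\tM$ be the element of least $\|\cdot\|_2$ in the closed convex hull of $\{d^*\alpha_t(d)\mid d\in\U(B)\}$. Then $\tau(a)\ge c^2$, and $da=a\alpha_t(d)$ for all $d\in B$. If $v\in\U(M_0)$ normalizes $B$, then $va\alpha_t(v^*)a^*$ commutes with $B$, so it lies in $M$. Such unitaries span a weakly dense subspace of $M_0$. Hence $a\alpha_t(M_0)a^*\subset M$.

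Let $p_1,\dots,p_n\in A_0$ be a partition of $1$ into projections of trace $1/n$. Put $q_i=\alpha_t(p_i)$ and
$$S_n(x,y)=\Big(\sum_i\|E_M(xq_iy)\|_2^2\Big)^{1/2},\qquad x,y\in\tM.$$
As $aq_ia^*\in M$, we have $S_n(a,a^*)=\|\sum_iq_ia^*aq_i\|_2\ge\tau(a^*a)>0$ for all $n$.

On the other hand, let $x=u_gb$ and $y=b'u_h$ with $b,b'\in\tA$. Then $|E_A(bb'q_i)|\le\|bb'\|\Phi_t(p_i)$, so (1.1.1) gives
$$S_n(x,y)^2\le\|bb'\|^2\,n^{1-2/(1+\cos^2t)}\to0.$$
Moreover, $S_n$ is a seminorm in each variable and is at most $\min(\|x\|\|y\|_2,\|x\|_2\|y\|)$. By Kaplansky's theorem $S_n(x,y)\to0$ for all $x,y\in\tM$, a contradiction.
\end{proof}

The next statement is a quantitative variant of the results on commutants of rigid sequences in ([Io], Section 3) and ([Bo], Section 2.3).

\begin{corollary}\label{inB}
Let $B\subset M_0$ be exotic, $0<t<\pi/2$ and $\delta>0$. There is $F$ such that
$$\|x-P_F(x)\|_2\le2\|\alpha_t(x)-x\|_2+4\delta$$
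for every subunital family $x$ in $B$.
\end{corollary}

\begin{proof}
By \ref{nonrigid} there is $d\in\U(B)$ such that $\xi=\alpha_t(d)$ satisfies $\|E_M(\xi)\|_2<\delta$. Since $\xi$ commutes with $\alpha_t(x)$, we have $\|[\xi,x]\|_2\le2\|\alpha_t(x)-x\|_2$. Now apply \ref{mix}.$2^\circ$.
\end{proof}

\section{A reflection principle}

\begin{notation}
Let $\omega$ be a free ultrafilter on $\mathbb N$. The maps $\alpha_t$ and $P_F$ act on the ultrapower $\tM^\omega\supset M^\omega$ term by term. Put
$$\mathcal N=A^\omega\rtimes G\subset M^\omega,\qquad\widetilde{\mathcal N}=\tA^\omega\rtimes G\subset\tM^\omega,$$
and let $E$ be the trace preserving conditional expectation of $\tM^\omega$ onto $\widetilde{\mathcal N}$. Then $E(x)=\lim_FP_F(x)$ in $\|\cdot\|_2$. Consequently $E$ commutes with $\alpha_t$, and $E(M^\omega)=\mathcal N$. Note also that $\tM\subset\widetilde{\mathcal N}$.
\end{notation}

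In the following theorem $\beta$ is applied to $\zeta$ only, although $x$ need not be fixed by $\beta$.

\begin{theorem}\label{refl}
Let $y\in M^\omega$ satisfy $E(y)=0$. Let $\xi\in\tM$ and put $x=E(y\xi y^*)$. Then
$$\|[x,\zeta]\|_2=\|[x,\beta(\zeta)]\|_2\qquad\text{for all }\zeta\in\tM.$$
\end{theorem}

\begin{proof}
Choose finite rank orthogonal projections $p_j\nearrow1$ on $H$. Let $\beta_j$ be the automorphism of $\tA$ given by $1\oplus(1-2p_j)\in\mathcal O(H\oplus H)$. It does not commute with $\sigma$, but it defines a unitary operator $V_j$ on $L^2(\tM)$ by
$$V_j\Big(\sum_gu_gc_g\Big)=\sum_gu_g\beta_j(c_g),\qquad c_g\in L^2(\tA).$$
This operator commutes with every $P_F$ and with left multiplication by every $u_g$. Since $\beta_j$ is the identity on the $G$-invariant algebra $A$, it also commutes with left multiplication by $A$, hence by all of $M$.

For $z=(z_n)$ and $z'=(z_n')$ in $\tM^\omega$, write $z\rs z'$ if
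$$\lim_{j\to\infty}\lim_{n\to\omega}\|V_j(z_n)-z'_n\|_2=0.$$
This relation is linear and closed under $\|\cdot\|_2$-limits. It implies $\|z\|_2=\|z'\|_2$, and $1\rs1$. We claim that if $z\rs z'$, then:

\smallskip
$(a)$ $mz\rs mz'$ for all $m\in M^\omega$;

$(b)$ $E(z)\rs E(z')$;

$(c)$ if $E(z)=0$, then $\zeta z\rs\zeta z'$ for all $\zeta\in\tM$;

$(d)$ if $E(z)=z$, then $\zeta z\rs\beta(\zeta)z'$ for all $\zeta\in\tM$.
\smallskip

Properties $(a)$ and $(b)$ follow from the commutation properties of $V_j$. The products $m\,\w(0\oplus\eta)$, with $m\in M$ and $\eta\in H$, span a $\|\cdot\|_2$-dense subspace of $\tM$. By $(a)$, it is therefore enough to prove $(c)$ and $(d)$ for $\zeta=\w(0\oplus\eta)$.

We may assume $\|z_n\|\le1$. Write $z_n=\sum_gu_gc_{n,g}$ and, for a given $j$, put $f_{n,g}=\beta_j(|c_{n,g}|^2)$. Then
$$\sum_gf_{n,g}=\beta_j(E_{\tA}(z_n^*z_n))\le1,\qquad\sum_{g\in F}\tau(f_{n,g})=\|P_F(z_n)\|_2^2.$$
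With $\eta_g=\pi(g)^{-1}\eta$ we have $\zeta u_g=u_g\w(0\oplus\eta_g)$, and so
\begin{align}
\|V_j(\zeta z_n)-\zeta V_j(z_n)\|_2^2&=\sum_g\tau\big(f_{n,g}\,|\w(0\oplus2p_j\eta_g)-1|^2\big),\tag{2.2.1}\\
\|V_j(\zeta z_n)-\beta(\zeta)V_j(z_n)\|_2^2&=\sum_g\tau\big(f_{n,g}\,|\w(0\oplus2(1-p_j)\eta_g)-1|^2\big).\tag{2.2.2}
\end{align}

If $(e_l)$ is an orthonormal basis of $p_jH$ and $\eta'\in p_jH$, then $|\w(0\oplus\eta')-1|^2\le\|\eta'\|^2\sum_lW_{0\oplus e_l}^2$ pointwise. Thus, for every $F$, the quantity (2.2.1) is at most
$$4\|P_F(z_n)\|_2^2+4\operatorname{rank}(p_j)\sup_{g\notin F}\|p_j\eta_g\|^2.$$
If $E(z)=0$, the first term tends to $0$ as $n\to\omega$. The second tends to $0$ as $F\nearrow G$, because $\pi$ is mixing. So (2.2.1) tends to $0$ along $\omega$ for each $j$, which proves $(c)$.

Since $\|\w(0\oplus\eta')-1\|_2\le\|\eta'\|$, the quantity (2.2.2) is at most
$$4\|z_n-P_F(z_n)\|_2^2+4\sum_{g\in F}\|(1-p_j)\eta_g\|^2.$$
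If $E(z)=z$, let first $n\to\omega$, then $j\to\infty$, then $F\nearrow G$. This proves $(d)$.

Now let $\zeta\in\tM$ be arbitrary. From $1\rs1$ and $(d)$ we get $\zeta\rs\beta(\zeta)$, and then $y^*\zeta\rs y^*\beta(\zeta)$ by $(a)$. As $E(y^*\zeta)=E(y^*)\zeta=0$, property $(c)$ gives $\xi y^*\zeta\rs\xi y^*\beta(\zeta)$. Applying $(a)$ and $(b)$, we obtain
$$x\zeta\rs x\beta(\zeta).$$
The case $\zeta=1$ reads $x\rs x$, so $\zeta x\rs\beta(\zeta)x$ by $(d)$. Subtracting, $[x,\zeta]\rs[x,\beta(\zeta)]$, and the two norms are equal.
\end{proof}

\section{A Cartan conjugacy criterion}

For an abelian subalgebra $B$ of a von Neumann algebra $P$, put
$$\mathcal G_P(B)=\{z\in P\mid zBz^*\subset B,\ z^*Bz\subset B\}.$$
The following is a restatement of Theorem \ref{crit}.

\begin{theorem}\label{tight}
If $B\subset M_0$ is exotic, then every bounded rigid subset of $\mathcal G_{M_0}(B)$ is tight.
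\end{theorem}

\begin{proof}
Let $\mathcal R=\{x\in M^\omega\mid\lim_{t\to0}\|\alpha_t(x)-x\|_2=0\}$. This is a $\|\cdot\|_2$-closed $*$-subalgebra of $M^\omega$, hence a von Neumann subalgebra. It contains $M$, and it is invariant under $E$ and all $P_F$. Put $C=B^\omega\cap\mathcal R$. By \ref{inB},
$$B\subset C\subset\mathcal N.$$

Suppose that $S\subset\mathcal G_{M_0}(B)$ is bounded, rigid and not tight. Choose $F_n\nearrow G$ and $v_n\in S$ with $\inf_n\|v_n-P_{F_n}(v_n)\|_2>0$. Then $v=(v_n)$ satisfies
$$v\in\mathcal R\setminus\mathcal N,\qquad vCv^*\subset C,\qquad v^*Cv\subset C.$$
We have $|v^*|\in C\subset\mathcal N$. The partial isometry $v'$ in the polar decomposition $v=|v^*|v'$ is the strong limit of the contractions $(|v^*|+1/m)^{-1}v$, so it has the same three properties. We may thus assume that $v$ is a partial isometry. Then $\varphi(c)=vcv^*$ is a normal $*$-homomorphism of $C$ into $C$. Also, $vc=\varphi(c)v$ and $cv=v(v^*cv)$ for all $c\in C$.

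Put $y=\frac12(v-E(v))$. This is a non-zero contraction in $\mathcal R$ with $E(y)=0$. Since $C\subset\mathcal N$,
$$yc=\varphi(c)y,\qquad cy=y(v^*cv),\qquad c\in C.$$
By the second relation and its adjoint, $yy^*$ commutes with $C$. Hence $h=E(yy^*)$ is a non-zero positive contraction in $\mathcal R\cap\mathcal N\cap C'$. By the first relation,
\begin{equation}
E(yby^*)=\varphi(b)h,\qquad b\in B.\tag{3.1.1}
\end{equation}
In particular $\varphi(1)h=h$, so $\|\varphi(b)h\|_2=\|h\|_2$ for $b\in\U(B)$.

\medskip\noindent
{\it Step 1. There is $F$ such that $\|P_F(\varphi(b)h)\|_2\ge\|h\|_2/2$ for all $b\in\U(B)$.}

Fix $t\in(0,\pi/4)$ such that $\varepsilon=\|\alpha_t(y)-y\|_2\le\|h\|_2/32$. Let $b,d\in\U(B)$ and put $x=E(y\alpha_t(b)y^*)$. By (3.1.1),
$$\|x-\alpha_t(\varphi(b)h)\|_2\le2\varepsilon.$$
Since $\varphi(b)h$ commutes with $d$, it follows that $\|[x,\alpha_t(d)]\|_2\le4\varepsilon$. Now $\beta(\alpha_t(d))=\alpha_{-t}(d)$, so Theorem \ref{refl} gives $\|[x,\alpha_{-t}(d)]\|_2\le4\varepsilon$. Therefore $\|[\alpha_t(\varphi(b)h),\alpha_{-t}(d)]\|_2\le8\varepsilon$, that is,
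\begin{equation}
\|[\varphi(b)h,\alpha_{-2t}(d)]\|_2\le8\varepsilon\qquad\text{for all }b,d\in\U(B).\tag{3.1.2}
\end{equation}
By \ref{nonrigid}, we can fix $d$ with $\|E_M(\alpha_{-2t}(d))\|_2<\delta=\|h\|_2/16$. Let $F$ be given by \ref{mix}.$2^\circ$ for $\xi=\alpha_{-2t}(d)$. The inequality in that lemma passes to contractions in $M^\omega$. With (3.1.2) it yields
$$\|(1-P_F)(\varphi(b)h)\|_2\le8\varepsilon+4\delta\le\|h\|_2/2$$
for all $b\in\U(B)$, which proves Step 1.

\medskip\noindent
{\it Step 2. There exist a non-zero contraction $z\in\mathcal R$ and a $*$-homomorphism $\rho:B\to A^\omega$ such that $zb=\rho(b)z$ for all $b\in B$.}

Let $D\subset A^\omega$ be the unital von Neumann algebra generated by the $G$-translates of the Fourier coefficients of all elements of $\varphi(B)\cup\{h\}$. It has separable predual and lies in $\mathcal R$. So $P=D\rtimes G$ is contained in $\mathcal R\cap\mathcal N$, and it contains $\varphi(B)$, $h$ and the support projection $q$ of $h$.

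Every unitary of $Q=\varphi(B)q$ has the form $\varphi(b)q$ with $b\in\U(B)$. By Step 1,
$$\sum_{g\in F}\|E_D(\varphi(b)q\,hu_g^*)\|_2^2\ge\|h\|_2^2/4.$$
Theorem \ref{inter} thus provides a non-zero partial isometry $w\in Pq$ and a $*$-homomorphism $\rho:B\to D$ with $w\varphi(b)=\rho(b)w$ for all $b\in B$. Put $z=wy\in\mathcal R$. Then $zb=w\varphi(b)y=\rho(b)z$. Moreover $z\neq0$, because $E(zz^*)=whw^*\ne0$.

\medskip\noindent
{\it Step 3. The contradiction.}

Let $0<t<\pi/2$ and put $\varepsilon_t=\|\alpha_t(z)-z\|_2$. Let $b,d\in\U(B)$ and $\xi=\alpha_t(b)$. Applying $\alpha_t$ to $zb=\rho(b)z$ gives $\|z\xi-\alpha_t(\rho(b))z\|_2\le2\varepsilon_t$. Hence
$$\|z\xi d-\alpha_t(\rho(b))\rho(d)z\|_2\le2\varepsilon_t,\qquad\|zd\xi-\rho(d)\alpha_t(\rho(b))z\|_2\le2\varepsilon_t.$$
The elements $\rho(d)$ and $\alpha_t(\rho(b))$ belong to the abelian algebra $\tA^\omega$. So $\|z\xi d-zd\xi\|_2\le4\varepsilon_t$. Put $a=E_{\tM}(z^*z)$, which lies in $M$ since $z\in M^\omega$. Squaring the last inequality, we get
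$$2\|z\|_2^2\le16\varepsilon_t^2+2\operatorname{Re}\tau(d^*\xi^*ad\xi)\le16\varepsilon_t^2+2\|E_M(\xi^*ad\xi)\|_2.$$

Given $\delta>0$, use \ref{nonrigid} to choose $b$ with $\|E_M(\xi)\|_2<\delta$. Then let $d$ run through an escaping sequence $d_n\in\U(B)$. The sequence $ad_n$ escapes too, as one sees by approximating $a$ by finite Fourier sums. By \ref{mix}.$1^\circ$ we obtain $2\|z\|_2^2\le16\varepsilon_t^2+6\delta$. Letting $\delta\to0$ and $t\to0$ gives $z=0$, a contradiction.
\end{proof}

\section{Rigid sets and the comultiplication}

\begin{notation}\label{gms}
We now consider a Cartan subalgebra $B\subset M_0$ with an amplification of group measure space type. Precisely, let $k\ge1$, let $D_k\subset M_k(\mathbb C)$ be the diagonal subalgebra, and write $P^{(k)}=M_k(\mathbb C)\otimes P$ for any algebra $P$. Let $p\in D_k\otimes B$ be a projection with $p\ge e_{11}\otimes1$. Put $N=pM_0^{(k)}p$ and $B_1=(D_k\otimes B)p$. We assume that
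$$N=B_1\rtimes\Lambda,$$
with canonical unitaries $v_s$, $s\in\Lambda$. We normalize the trace of $\tM^{(k)}$ by $\tau(p)=1$, and let $\alpha_t$, $\Phi_t$, $P_F$ act on matrices entry by entry.

Put $\mathcal P=M^{(k)}\ot M^{(k)}$, $\widetilde{\mathcal P}=\tM^{(k)}\ot\tM^{(k)}$ and $\ta_t=\alpha_t\otimes\alpha_t$. Rigid and tight subsets of $\mathcal P$ are defined by means of $\ta_t$ and $P_F\otimes P_F$. As in [PV1], consider the trace preserving embedding
$$\Delta:N\to N\ot N\subset\mathcal P,\qquad\Delta(bv_s)=bv_s\otimes v_s,\qquad b\in B_1,\ s\in\Lambda.$$
\end{notation}

\begin{proposition}\label{transfer}
Assume $B$ is exotic, and let $S\subset(N)_1$. If $\Delta(S)$ is rigid, then $\Delta(S)$ is tight.
\end{proposition}

\begin{proof}
For $0\le t\le\pi/2$, the operator $\Phi_t\otimes\Phi_t$ is dominated by both $\Phi_t\otimes1$ and $1\otimes\Phi_t$. So there are $t_j\searrow0$ in $(0,\pi/2)$, $j\ge1$, such that for all $x\in S$,
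$$\|(\alpha_{t_j}\otimes\id)\Delta(x)-\Delta(x)\|_2^2\le4^{-j},\qquad\|(\id\otimes\alpha_{t_j})\Delta(x)-\Delta(x)\|_2^2\le4^{-j}.$$
For $z\in M^{(k)}$ put $\ell(z)=\sum_j2^j\|\alpha_{t_j}(z)-z\|_2^2$. Each set $\{\ell\le R\}$ is rigid, by the monotonicity noted in \ref{nota}.

The entries of any $z\in\mathcal G_N(B_1)$ lie in $\mathcal G_{M_0}(B)$. Indeed, for $b\in B$ the element $z_{il}bz_{il}^*$ is the $(i,i)$ entry of $z(e_{ll}\otimes b)z^*\in B_1$, and the same applies to $z^*$. By Theorem \ref{tight}, the set $\{z\in\mathcal G_N(B_1)\mid\|z\|\le L,\ \ell(z)\le R\}$ is therefore tight for all $L$ and $R$. This has the following consequence.

\smallskip\noindent
(4.2.1) {\it For all $L,\delta>0$ there is $F$ with the following property. If $m_s\ge0$ and $z_s\in\mathcal G_N(B_1)$ satisfy $\sum m_s\le1$, $\|z_s\|\le L$ and $\sum m_s\ell(z_s)\le1$, then $\sum m_s\|z_s-P_F(z_s)\|_2^2\le\delta^2$.}

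\smallskip\noindent
Indeed, by Markov's inequality the indices with $\ell(z_s)>R$ contribute at most $L^2/R$ to the last sum.

Let $x=\sum_sb_sv_s\in S$, with $b_s\in B_1$. Omit the zero terms, and put $m_s=\|b_s\|_2^2$ and $z_s=m_s^{-1/2}b_sv_s$. Then $\sum m_s\le1$ and
$$\Delta(x)=\sum_sm_s^{1/2}z_s\otimes v_s,$$
where both $(z_s)$ and $(v_s)$ are orthonormal. It follows that $\sum m_s\ell(z_s)\le1$, that $\sum m_s\ell(v_s)\le1$, and that
\begin{equation}
\|(1-P_F\otimes P_F)\Delta(x)\|_2^2\le\sum_sm_s\|z_s-P_F(z_s)\|_2^2+\sum_sm_s\|v_s-P_F(v_s)\|_2^2.\tag{4.2.2}
\end{equation}
By (4.2.1), the second sum tends to $0$ as $F\nearrow G$, uniformly in $x\in S$. The $z_s$ have no common bound, so for the first sum we need to truncate them.

Put $c_s=|z_s^*|=m_s^{-1/2}|b_s|$. The Powers--St\o rmer inequality gives
$$\|\alpha_t(c_s)-c_s\|_2^2\le\|\alpha_t(z_sz_s^*)-z_sz_s^*\|_1\le2\|\alpha_t(z_s)-z_s\|_2.$$
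By the Cauchy--Schwarz inequality, $\sum m_s\|\alpha_t(c_s)-c_s\|_2^2\to0$ as $t\to0$, uniformly in $x\in S$. Also $\sum m_sc_s^2=E_{B_1}(xx^*)\le1$. So each of the $k$ diagonal entries of $(m_s^{1/2}c_s)_s$ is a subunital family in $B$.

Fix $\delta>0$. By \ref{inB}, and since $\|c-\Phi_t(c)\|_2\le\|c-\alpha_t(c)\|_2$, there are $t\in(0,\pi/2)$ and a finite set $F_0$, both independent of $x$, such that
$$\sum_sm_s\|c_s-\Phi_tP_{F_0}(c_s)\|_2^2\le\delta^2.$$
We have $\|c_s\|_2=1$. By (1.1.1), the $k^2|F_0|$ Fourier coefficients of the entries of $\Phi_tP_{F_0}(c_s)$ are bounded in $L^q$, where $q=1+\cos^{-2}t>2$, uniformly in $s$ and $x$. Truncating these functions, we find $L$, independent of $s$ and $x$, such that $\Phi_tP_{F_0}(c_s)$ is within $\|\cdot\|_2$-distance $\delta$ of the closed convex set
$$\mathcal C_L=\{a\in\tM^{(k)}\mid\|a\|\le L\}.$$
Since $z_s$ is $c_s$ times a unitary of $N$, we conclude that $\sum m_s\operatorname{dist}(z_s,\mathcal C_L)^2\le4\delta^2$.

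The nearest point projection onto $\mathcal C_L$ is $z\mapsto f(|z^*|)z$, where $f(\lambda)=\min(1,L/\lambda)$. It is $1$-Lipschitz for $\|\cdot\|_2$ and commutes with all $\alpha_t$. So the elements $z_s'=f(c_s)z_s\in B_1v_s$ satisfy
$$\|z_s'\|\le L,\qquad\ell(z'_s)\le\ell(z_s),\qquad\sum_sm_s\|z_s-z_s'\|_2^2\le4\delta^2.$$
Applying (4.2.1) to $(z'_s)$ gives $F$, independent of $x$, for which the first sum in (4.2.2) is at most $9\delta^2$.
\end{proof}

\section{An obstruction to tightness}

The next result uses only the following fact about $\mathcal P$: it is a matrix algebra over $(A\ot A)\rtimes(G\times G)$, with $A\ot A$ abelian. The idea is that large random sums of the elements $u_gau_h$ have moments of circular size, while their Fourier coefficients in $\mathcal P$ have Gaussian moments.

\begin{proposition}\label{moments}
Let $\iota:M_0\to\mathcal P$ be a non-zero normal $*$-homomorphism, not necessarily unital. If $S\subset G$ is infinite, then $\{\iota(u_g)\mid g\in S\}$ is not tight.
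\end{proposition}

\begin{proof}
Fix a self-adjoint unitary $a\in A_0$ with $\tau(a)=0$. For $i=(g,h)\in S\times S$ put $z_i=u_gau_h$. Choose subsets $S_n\subset S$ with $|S_n|=n$. Let $\epsilon_i$ be independent standard complex Gaussian variables, with expectation denoted by $\mathbb E$, and put
$$T_n=\frac1n\sum_{i\in S_n\times S_n}\epsilon_iz_i.$$
We claim that for every integer $r\ge1$,
\begin{equation}
\limsup_{n\to\infty}\ \mathbb E\,\tau((T_nT_n^*)^r)\le4^r.\tag{5.1.1}
\end{equation}

We use the multiple mixing of Gaussian actions. For $a_0,\dots,a_m\in A$,
$$\tau\big(a_0\sigma_{g_1}(a_1)\cdots\sigma_{g_m}(a_m)\big)-\tau(a_0)\,\tau\big(\sigma_{g_1}(a_1)\cdots\sigma_{g_m}(a_m)\big)\to0$$
when all $g_l\to\infty$, whatever their relative positions. For $a_l=\w(\eta_l\oplus0)$ this holds because $\langle\eta_0,\sum_{l\ge1}\pi(g_l)\eta_l\rangle\to0$. The general case follows by Kaplansky's theorem. So, given $\varepsilon>0$, there is $F=F^{-1}$ such that
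\begin{equation}
|\tau(a\,\sigma_{g_1}(a)\cdots\sigma_{g_{2r-1}}(a))|\le\varepsilon\qquad\text{whenever }g_1,\dots,g_{2r-1}\notin F.\tag{5.1.2}
\end{equation}

By Wick's formula,
$$\mathbb E\,\tau((T_nT_n^*)^r)=\sum_{\kappa\in\operatorname{Sym}(r)}\ \frac1{n^{2r}}\sum_{i_1,\dots,i_r\in S_n\times S_n}\tau\big(z_{i_1}z_{i_{\kappa(1)}}^*\cdots z_{i_r}z^*_{i_{\kappa(r)}}\big).$$
Fix $\kappa$. We regard the inner average as an expectation over the $2r$ components of $i_1,\dots,i_r$. These are independent variables, uniform on $S_n$, which we call {\it letters}. The product under the trace has $2r$ factors, each consisting of a copy of $a$ between two letters or their inverses. The permutation $\kappa$ determines a pairing $l\leftrightarrow l^*$ of $\{1,\dots,2r\}$, in which paired factors carry the same two letters. At most $4^r$ permutations give a non-crossing pairing, and each contributes at most $1$ in absolute value. It remains to show that the contribution of any other $\kappa$ tends to $0$.

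Choose $l$ such that $\{l,l^*\}$ crosses another pair. Write the product as $\sigma_{\gamma_1}(a)\cdots\sigma_{\gamma_{2r}}(a)u_\gamma$. For $l'\ne l$, the element $\gamma_l^{-1}\gamma_{l'}$ or its inverse is the word formed by the letters lying between the $l$-th and the $l'$-th copy of $a$. Some letter occurs exactly once in this word:
\begin{itemize}
\item If $l'=l^*$, take a letter of a pair that crosses $\{l,l^*\}$.
\item If $l^*$ lies strictly between $l$ and $l'$, the word contains both letters of the factor $l^*$, but only one letter of the factor $l$. Take the other one.
\item In the remaining case, take the letter of the factor $l$ that belongs to the word.
\end{itemize}
Conditioning on all other letters, we see that $\gamma_l^{-1}\gamma_{l'}\in F$ with probability at most $|F|/n$. By (5.1.2), the contribution of $\kappa$ is at most $\varepsilon+2r|F|/n$ in absolute value. This proves (5.1.1).

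Suppose now that $\{\iota(u_g)\mid g\in S\}$ is tight. The product of two bounded tight sets is tight: approximate the first factor by its image under $P_F\otimes P_F$, whose norm is at most $|F|^2$ times larger, and then approximate the second factor. So $\{\iota(z_i)\mid i\in S\times S\}$ is tight. All its elements have the same non-zero $\|\cdot\|_2$.

Call $Q:\mathcal P\to A\ot A$ a {\it coefficient map} if it extracts one Fourier coefficient of one matrix entry. By tightness, there are $c>0$ and a finite set $\mathcal Q$ of coefficient maps such that $\sum_{Q\in\mathcal Q}\|Q(\iota(z_i))\|_2^2\ge c|\mathcal Q|$ for all $i$. For each $n$ we can thus choose $Q\in\mathcal Q$ such that the function
$$f_n=\frac1{n^2}\sum_{i\in S_n\times S_n}|Q(\iota(z_i))|^2\in A\ot A$$
has integral at least $c$. At each point of the underlying probability space, $Q(\iota(T_n))$ is a complex Gaussian variable of variance $f_n$. Hence
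$$\mathbb E\int|Q(\iota(T_n))|^{2r}=r!\int f_n^r\ge r!\,c^r.$$

Compressions, multiplications by unitaries and conditional expectations are contractive in every $L^{2r}$. Also, $\iota$ multiplies the trace by a constant, since $M_0$ is a factor. So there is a constant $K$, independent of $r$ and $Q$, with $\int|Q(\iota(x))|^{2r}\le K\tau((xx^*)^r)$ for all $x\in M_0$. Together with (5.1.1), this gives $r!\,c^r\le K4^r$ for all $r$, which is false for large $r$.
\end{proof}

\section{Strong rigidity results}

\begin{theorem}\label{dich}
With the notations \ref{nota} and \ref{gms}, assume that $B$ is exotic. Then:

$(i)$ $G$ has the Haagerup property.

$(ii)$ If $\pi$ is tempered, then $G\in\QH$.
\end{theorem}

\begin{proof}
Define $\iota:M_0\to\mathcal P$ by $\iota(x)=\Delta(e_{11}\otimes x)$. Put $U_g=\iota(u_g)$ and $e=U_1=\iota(1)$. Since $G$ is countable, we can choose $t_j\searrow0$ in $(0,\pi/2)$ such that, with $\varepsilon_j(g)=\|\ta_{t_j}(U_g)-U_g\|_2$,
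$$\psi(g)=\sum_j4^j\varepsilon_j(g)^2<\infty\qquad\text{for all }g\in G.$$
If $\psi$ is bounded on $S\subset G$, then $\{U_g\mid g\in S\}$ is rigid. By \ref{transfer} it is tight, and by \ref{moments} the set $S$ is finite. Thus $\psi$ is proper.

\medskip
$(i)$. The elements $U'_g=U_g+1-e$ form a unitary representation of $G$ in $\mathcal P$. Define $\psi'$ like $\psi$, with $U_g'$ in place of $U_g$. Then $|\psi'^{1/2}-\psi^{1/2}|\le\psi(1)^{1/2}$, so $\psi'$ is finite and proper. Its $j$-th term is $4^j\|\kappa_j(g)1-1\|_2^2$, where $\kappa_j$ is the unitary representation $\kappa_j(g)\xi=\ta_{t_j}(U'_g)\,\xi\,{U'_g}^*$ on $L^2(\widetilde{\mathcal P})$. Hence $\psi'$ is conditionally negative definite.

\medskip
$(ii)$. Let $\mathcal K=L^2(\widetilde{\mathcal P})\ominus L^2(\mathcal P)$. We first check, by standard bimodule arguments (cf.\ [Po5], [IPV]), that the representation $\kappa(g)=\Ad(U_g)$ on $e\mathcal Ke$ is tempered. Call a bimodule {\it weakly coarse} if it is weakly contained in the coarse bimodule.

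The $M$-bimodule $L^2(\tM)\ominus L^2(M)$ is $(L^2(A)\ominus\mathbb C)\otimes L^2(M)$, where $au_g$ acts on the left by $\sigma_g\otimes au_g$, and $M$ acts on the right on the second factor. The representation on $L^2(A)\ominus\mathbb C$ is the sum of the symmetric powers of $\pi_{\mathbb C}$ of degree at least $1$, so it is tempered. Our bimodule is therefore weakly contained in $\ell^2(G)\otimes L^2(M)=L^2(M)\otimes_AL^2(M)$, which is weakly coarse since $A$ is abelian. Consequently
$$\mathcal H=p\big(L^2(\tM^{(k)})\ominus L^2(M^{(k)})\big)p$$
is weakly contained in the coarse $N$-bimodule $\mathcal C=L^2(N)\otimes L^2(N)$.

With $\mathcal L=pL^2(\tM^{(k)})p$, the bimodule $(p\otimes p)\mathcal K(p\otimes p)$ embeds into $(\mathcal H\otimes\mathcal L)\oplus(\mathcal L\otimes\mathcal H)$. So it is enough to see that $\mathcal C\otimes\mathcal L$ and $\mathcal L\otimes\mathcal C$ are weakly coarse when $N$ acts on both sides through $\Delta$. The unitary
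$$bv_s\otimes v_rb'\otimes\xi\mapsto bv_s\otimes v_rb'\otimes v_s\xi v_r$$
identifies a multiple of $\mathcal C$ with $\mathcal C\otimes\mathcal L$. As an $L(\Lambda)$-bimodule, $\mathcal C$ is a multiple of $\ell^2(\Lambda)\otimes\ell^2(\Lambda)$, and the unitary
$$v_s\otimes\xi\otimes v_r\mapsto v_s\xi v_r\otimes\delta_s\otimes\delta_r$$
identifies $L^2(N)\otimes_{B_1}\mathcal L\otimes_{B_1}L^2(N)$ with $\mathcal L\otimes\ell^2(\Lambda)\otimes\ell^2(\Lambda)$. This bimodule is weakly coarse because $B_1$ is abelian. Hence $e\mathcal Ke$ is a weakly coarse $M_0$-bimodule, and $\kappa$ is tempered.

Let $\Pi$ be the orthogonal projection onto $\mathcal K$, which is $\mathcal P$-bimodular. Define
$$q(g)=\bigoplus_j2^j\,e\,\Pi(\ta_{t_j}(U_g))\,U_g^*\ \in\ \bigoplus_je\mathcal Ke.$$
As $\Pi(U_g)=0$, we have $\|q(g)\|^2\le\psi(g)$. Replacing $\ta_{t_j}(U_{hgh'})$ by $U_h\ta_{t_j}(U_g)U_{h'}$ causes an error of at most $\varepsilon_j(h)+\varepsilon_j(h')$. Therefore
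$$\|q(hgh')-\kappa^{\oplus\infty}(h)q(g)\|\le\psi(h)^{1/2}+\psi(h')^{1/2}\qquad\text{for all }g,h,h'\in G.$$

It remains to see that $q$ is proper. With $\Psi=\Phi_{t_j}\otimes\Phi_{t_j}$ we have $0\le\Psi\le1$, so
$$\|\Pi(\ta_{t_j}(U_g))\|_2^2=\langle(1-\Psi^2)U_g,U_g\rangle\ge\langle(1-\Psi)U_g,U_g\rangle=\varepsilon_j(g)^2/2.$$
Also $\|e\,\ta_{t_j}(U_g)\,e-\ta_{t_j}(U_g)\|_2\le2\varepsilon_j(1)$. It follows that $\|q(g)\|\ge(\psi(g)/2)^{1/2}-2\psi(1)^{1/2}$.
\end{proof}

\begin{proof}[Proof of \ref{main}]
By $(*)$ we can write $L^\infty(X)=A_0$ and $L^\infty(X)\rtimes G=M_0$, as in \ref{nota}. Amplifying the Cartan inclusion $\theta(L^\infty(Y))\subset M_0^t$ by $1/t$ gives a Cartan subalgebra $B\subset M_0$ (see [Po1] for amplifications of Cartan inclusions). We must show that $B$ is not exotic.

Replacing $\Lambda\act Y$ by $\Lambda\times\mathbb Z/n\mathbb Z\act Y\times\mathbb Z/n\mathbb Z$ multiplies $t$ by $n$ and does not change $B$. So we may assume $t\ge1$, and we are then in the situation of \ref{gms}. If $B$ were exotic, Theorem \ref{dich} would contradict $(**)$. The last sentence of \ref{main} follows from the correspondence between isomorphisms of Cartan inclusions and orbit equivalences ([FM]).
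\end{proof}

The next lemma records familiar obstructions to membership in $\QH$ (cf.\ [ChS] and Chapter 15 of [BO]). We give the proof, since we do not assume exactness. Recall that $G$ is inner amenable if it has a conjugation invariant mean that vanishes on finite sets.

\begin{lemma}\label{notQH}
A non-amenable group satisfying \ref{bern}$(iii)$ or \ref{bern}$(iv)$ is not in $\QH$.
\end{lemma}

\begin{proof}
Let $G\in\QH$. Normalizing $q$, we get a tempered representation $(\kappa,\mathcal K)$ and unit vectors $\zeta(g)\in\mathcal K$ with
\begin{equation}
\lim_{g\to\infty}\|\zeta(hgh')-\kappa(h)\zeta(g)\|=0\qquad\text{for all }h,h'\in G.\tag{6.2.1}
\end{equation}

In case $(iii)$, there are a non-amenable subgroup $G_1$ and a mean $m$ on $G$ which vanishes on finite sets and is invariant under conjugation by $G_1$. (If an infinite subgroup has non-amenable centralizer $G_1$, take $m$ supported on that subgroup.) By (6.2.1), the state $T\mapsto m(g\mapsto\langle T\zeta(g),\zeta(g)\rangle)$ on the bounded operators on $\mathcal K$ is $\Ad\kappa(G_1)$-invariant. So the tempered representation $\kappa\otimes\bar\kappa$ has almost $G_1$-invariant vectors ([Be]). Then $G_1$ is amenable, a contradiction.

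In case $(iv)$, let $G$ be a lattice in $L=L_1\times L_2$. We may assume that $L_1$ is non-amenable. Choose a Borel section $s:L/G\to L$ and put $c(l,z)=s(lz)^{-1}l\,s(z)\in G$. Let $l_n\to\infty$ in $L_2$. The maps $f_n(z)=c(l_n,z)^{-1}$ tend to infinity in measure. For $h\in L_1$, the cocycle identity gives
$$f_n(hz)=c(h,z)\,f_n(z)\,c(h,l_nz)^{-1},$$
and the distribution of $c(h,l_nz)$ does not depend on $n$. By (6.2.1), the unit vectors $\zeta\circ f_n\in L^2(L/G,\mathcal K)$ of the induced representation are asymptotically invariant under each $h\in L_1$. By dominated convergence, every probability density on $L_1$ then acts with norm $1$. The induced representation and its restriction to $L_1$ are tempered. So $L_1$ is amenable, again a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{bern}]
The action $\sigma$ is a quotient of $G\act\mathbb T^G$, which is isomorphic to the Gaussian action of the regular representation. So $\sigma$ satisfies $(*)$ and is tempered.

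$(i)$. Suppose $G$ has the Haagerup property. Then so does $\mathbb Z\wr G$ ([CSV]). The algebra $L(\Lambda)$ embeds into an amplification of $L(\mathbb Z\wr G)=L^\infty(\mathbb T^G)\rtimes G$. The Haagerup property of finite von Neumann algebras passes to amplifications and to subalgebras, and for a group algebra it is equivalent to that of the group (see [Jo]). So $\Lambda$ has the Haagerup property too. Thus, in case $(i)$, condition $(**)(a)$ holds.

$(ii)$. Weakly amenable groups are exact ([BO], Chapter 12). If $G$ is exact and not bi-exact, then $G\notin\QH$ by ([PV3], Proposition 2.7), so $(**)(b)$ holds. If $G$ is non-amenable, weakly amenable and bi-exact, then the factor of any free ergodic p.m.p.\ action of $G$ has a unique Cartan subalgebra up to unitary conjugacy ([PV3], Theorem 1.1).

In cases $(iii)$ and $(iv)$, condition $(**)(b)$ holds by \ref{notQH}.
\end{proof}

\begin{notation}\label{facts}
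A group $G$ lies in $\mathcal B$ if the following holds for every p.m.p.\ action $G\act Z$: each cocycle of $G\act Z\times[0,1]^G$ with values in a group of Popa's class $\mathcal U_{\rm fin}$ is cohomologous to a cocycle that depends only on $Z$. The class $\mathcal U_{\rm fin}$ contains $\mathbb T$ and all countable groups. We use the following known facts.

$(a)$ $\mathcal B$ contains the groups having an infinite wq-normal subgroup with the relative property (T) ([Po4], Theorem 5.2). It contains the non-amenable inner amenable groups ([TD]; see the introduction of [BT]). It contains the lattices in $L_1\times L_2$, for locally compact second countable groups with $L_1$ non-amenable and $L_2$ non-compact ([BT]).

$(b)$ $\mathcal B$ is invariant under measure equivalence ([BT]).

$(c)$ If $G\in\mathcal B$, then every $\mathcal U_{\rm fin}$-valued cocycle of any Bernoulli action $G\act X$ is cohomologous to a homomorphism. For a diffuse base this is the definition, with $Z$ a point. In general, lift the cocycle to $X\times[0,1]^G$, which is a Bernoulli action with diffuse base, and apply the untwisting lemma of ([BT], Section 1).
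\end{notation}

\begin{proof}[Proof of \ref{super}]
A group having an infinite subgroup with the relative property (T) does not have the Haagerup property. With \ref{facts}$(a)$, this shows that each of $(1)$--$(3)$ implies the two assumptions. The rest is the usual passage from cocycle superrigidity to conjugacy ([Po4]), which we recall.

By \ref{bern}, after an inner perturbation $\theta$ maps $L^\infty(Y)$ onto $L^\infty(X')$, where $X'\subset X$ has measure $t$. It induces a bijection $X'\to Y$ that multiplies measures by $1/t$ and identifies the two orbit equivalence relations. In particular $G$ and $\Lambda$ are measure equivalent, so $G\in\mathcal B$ by \ref{facts}$(b)$.

Extend this bijection to a map $f_0:X\to Y$, by first moving each point of $X\setminus X'$ measurably into $X'$ along its orbit. The relation $f_0(gx)=c(g,x)f_0(x)$ defines a cocycle $c:G\times X\to\Lambda$. By \ref{facts}$(c)$ there are a measurable map $\phi:X\to\Lambda$ and a homomorphism $\delta_1:G\to\Lambda$ such that $f_1(x)=\phi(x)f_0(x)$ satisfies
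$$f_1(gx)=\delta_1(g)f_1(x).$$
Two points lie in the same $G$-orbit if and only if their images under $f_1$ lie in the same $\Lambda$-orbit. Also, $X$ has a countable partition into sets on which $f_1$ is injective and multiplies measures by $1/t$.

The translates of a non-null set of this partition under $\ker\delta_1$ are pairwise disjoint, by freeness of $\sigma$. So $\ker\delta_1$ is finite, hence trivial. If $f_1(x)=f_1(x')$, then $x'=gx$ for some $g$, and $\delta_1(g)$ fixes $f_1(x)$. Thus $g=1$, and $f_1$ is injective. Its range has measure $1/t\le1$. Hence $t=1$, and $f_1$ is an isomorphism of probability spaces. As it maps orbits onto orbits, $\delta_1$ is onto. So $(\delta,f)=(\delta_1^{-1},f_1^{-1})$ is a conjugacy.

The transformation $f_1\circ f_0^{-1}$ preserves almost every $\Lambda$-orbit, so it is implemented by a unitary normalizing $L^\infty(Y)$. After a second inner perturbation, $\theta\circ(\theta^{\delta,f})^{-1}$ is therefore the identity on $L^\infty(X)$. It then multiplies the $u_g$ by a $\mathbb T$-valued cocycle. By \ref{facts}$(c)$ this cocycle is cohomologous to a character $\gamma$, which gives $\theta=\Ad(u)\circ\theta^\gamma\circ\theta^{\delta,f}$.
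\end{proof}

\end{document}
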